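\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mm}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\grd}{\mathfrak g^6_d}
\newcommand{\vir}{\mathrm{virt}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The moduli spaces of curves of genus 22 and 23]
{A short proof that $\mm_{22}$ and $\mm_{23}$ are of general type}
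\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Farkas, Jensen and Payne that the
moduli spaces of curves of genus 22 and 23 are of general type. We use the same
divisors, defined by linear series of rank 6 lying on a quadric. Their
effectivity follows from one inequality, which bounds the transcendence degree
of the leading term of a quadric along a chain of elliptic curves. Their slopes
are computed by hand, in both genera at once.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The moduli space $\mm_g$ of stable complex curves is uniruled when $g$ is small
and of general type when $g$ is large. Near the transition, the classical
divisors of Brill--Noether theory do not decide between these alternatives, and
it is hard to show that the candidates to replace them are effective. The
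purpose of this paper is to give a short proof of the following theorem of
Farkas, Jensen and Payne \cite{FJP}.

\begin{theorem}\label{thm:main}
For $g=22$ and $g=23$, the variety $\mm_g$ is of general type.
\end{theorem}

\noindent
The corresponding statement for $g\geq 24$ is due to Harris, Mumford and
Eisenbud \cite{HM,H,EH87}. Recently Farkas and Verra proved that $\mm_{16}$ is
uniruled \cite{FV}, and Farkas used bundles of rank two to prove that
$\mm_{19}$ and $\mm_{20}$ are of general type, with a parallel virtual
calculation in genus 21 \cite{F26}. To our knowledge, \cite{FJP} contains the
only previous proof of Theorem~\ref{thm:main}. We keep its division of the
problem into three statements, and prove each without using any result of that
paper.

Throughout, $g\in\{22,23\}$ and $d=g+3$. A \emph{quadric} of a linear series
$(L,V)$ is a nonzero element of the kernel of $\Sym^2V\to H^0(L^{2})$.

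\subsection{Divisors of small slope}
Farkas proposed to study the locus of curves of genus $g$ carrying a $\grd$
with a quadric; see \cite{F10,FJP}. Its expected codimension is one. In
\S\ref{sec:construction} we use the Porteous formula to attach an integer
multiplicity to each of its divisorial components. This gives a \emph{virtual
divisor} $\fD_g$.

\begin{theorem}\label{thm:slope}
Let $a\lambda-\sum b_i\delta_i$ be the class of the closure of $\fD_g$ in
$\mm_g$. Then $b_0>0$, and
\[
\frac a{b_0}=\frac{17121}{2636}\ \text{ for }g=22,\qquad
\frac a{b_0}=\frac{470749}{72725}\ \text{ for }g=23 .
\]
Both ratios are less than $13/2$.
\end{theorem}

These values were found in \cite{FJP} with the help of computer algebra. We use
the same test curves and the same formula of Harris and Tu, but arrange the
calculation so that both genera are read from one table with seven columns.

\subsection{Strong Maximal Rank Conjecture}
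To obtain a divisor, one must know that a general curve has no $\grd$ with a
quadric. This is a case of the Strong Maximal Rank Conjecture of Aprodu and
Farkas \cite{AF}. It was proved tropically in \cite{FJP}, and with linked
linear series by Liu, Osserman, Teixidor i Bigas and Zhang \cite{LOTZ}. We
deduce it from a pointed version, which also controls the boundary. Write
$a_0(p)<\dots<a_6(p)$ for the vanishing sequence at a point $p$.

\begin{theorem}\label{thm:rank}
On a general pointed curve $(X,p)$ of genus $g-1$, no $\grd$ with
$a_1(p)\geq2$ has a quadric.
\end{theorem}

\subsection{Effectivity of the virtual divisor}
Excess intersection could make some multiplicities of $\fD_g$ negative. The
third statement excludes this.

\begin{theorem}\label{thm:finite}
The curves carrying infinitely many series $\grd$ with a quadric form a closed
subset of codimension at least two in $\cM_g$.
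\end{theorem}

Theorems~\ref{thm:rank} and~\ref{thm:finite} show that $\fD_g$ is effective,
and Theorem~\ref{thm:slope} then gives Theorem~\ref{thm:main}.

\subsection{Leading terms on chains of elliptic curves}
The proofs in \cite{FJP} and \cite{LOTZ} exhibit $28$ independent products of
sections for every degenerate linear series. This requires control of
individual sections along the whole degenerate curve, and hence a
classification of the ways in which their vanishing orders can switch.

We assume instead that a quadric exists, and follow only its leading term along
a chain of elliptic curves. At each node the leading term is a point of a small
projective space, and we record its transcendence degree over the field of
definition of the components already crossed. As long as the weight of the
leading term is constant, this degree cannot increase. It decreases whenever an
elliptic component imposes a condition and supplies no new monomial with which
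to satisfy it. A count of pairs of integers keeps track of these events, and
forces the degree to be negative at the end of the chain. Each step takes place
on one component, so switching plays no role. The resulting
Proposition~\ref{prop:chain} yields both Theorem~\ref{thm:rank} and
Theorem~\ref{thm:finite}.

Several ingredients are borrowed. The idea of following an element of a kernel
along a chain comes from the proof of the Gieseker--Petri theorem by Eisenbud
and Harris \cite{EH83}. It was applied to quadrics in \cite{T} and, in tropical
form, in \cite{JP}; a rank two version appears in \cite{F26}. Our weights are
the slopes of the tropical approach. The use of general gluing points, and the
two arguments with poles in Lemma~\ref{lem:elliptic}, come from
\cite[\S2]{LOTZ}. The plan for Theorem~\ref{thm:finite}, which is to impose a
ramification point and attach tails of genus two and three, comes from
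\cite[\S12]{FJP}. The main new point is the inequality \eqref{eq:main}.

\section{Preliminaries}

We recall the slope criterion, describe two test curves, and find reducible
curves that no divisor can avoid. We then define the leading term of a quadric.
Divisor classes have rational coefficients.

\subsection{Slopes of divisors}\label{sec:slopes}
Harris and Mumford \cite{HM} showed that
\[
K_{\mm_g}=13\lambda-2\delta_0-3\delta_1-2\delta_2-\dots-2\delta_{11},
\]
and that $\mm_g$ is of general type if this class is big. Let $\overline D$ be
the closure of an effective divisor on $\cM_g$, with class
$a\lambda-\sum b_i\delta_i$. Suppose $b_0>0$ and $a/b_0<13/2$. By
\cite[Theorem~1.1(c) and Corollary~1.2]{FP}, we have $b_1\geq12b_0-a$ and
$b_i\geq b_0$ for $1\leq i\leq11$. Hence $K_{\mm_g}-\frac2{b_0}\overline D$ is
the sum of a positive multiple of the big class $\lambda$ and an effective
boundary class. So the existence of such a divisor implies that $\mm_g$ is of
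general type.

\subsection{Test curves and intersection numbers}\label{sec:test}
Let $\fM$ be the stack of integral curves of arithmetic genus $g$ whose
singularities are nodes or ordinary cusps. It is a smooth Deligne--Mumford
stack. The singular curves form an irreducible divisor $\Delta_0$, and the
cuspidal curves have codimension two. Thus Mumford's relation
$\kappa=12\lambda-\delta_0$ holds on $\fM$.

Fix a general pointed curve $(X,p)$ of genus $h=g-1$. For a divisor $N$ of
degree two on $X$, the sheaf of rings $\CC+\cO_X(-N)$ defines a curve with one
node or cusp and normalization $X$. Taking $N_y=y+p$ or $N_y=2y$, for $y\in X$,
gives complete curves $F_0$ and $F_1$ in $\fM$, respectively. The degree of
$\lambda$ on each is minus the degree of the bundle with fibers $\cO_{N_y}$, so
it is $1$ on $F_0$ and $2-2h$ on $F_1$. The degree of $\kappa$ is the
self-intersection of $K_X+N$ on $X\times X$, which is $2h$ on $F_0$ and $0$ on
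$F_1$. For $D=a\lambda-b_0\delta_0$ we get
\begin{equation}\label{eq:test}
D\cdot F_0=2h\,b_0-(12b_0-a),\qquad D\cdot F_1=(2h-2)(12b_0-a).
\end{equation}

\subsection{A condition satisfied by every effective divisor}

\begin{lemma}\label{lem:meet}
Fix a stable pointed curve $X$ of genus $g-3$ and a smooth two-pointed curve
$E$ of genus one. Let $Z\subset\mm_g$ be the closure of an irreducible divisor
in $\cM_g$. Then $Z$ contains a curve of one of the following forms:
\begin{enumerate}
\item $T\cup X$, where $T$ is a smooth nonhyperelliptic curve of genus three,
attached at a point that is not a Weierstrass point;
\item a chain $T\cup E\cup X$, where $T$ is a smooth curve of genus two.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not, and let $\jmath\colon\mm_{3,1}\to\mm_g$ be the map that attaches
$X$. Then $\jmath^*Z$ is an effective divisor supported on the boundary, the
hyperelliptic divisor $H$ and the Weierstrass divisor $W$. By \cite{HM,Cuk},
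\[
[H]=9\lambda-\delta_0-3\delta_1-3\delta_2,\qquad
[W]=6\psi-\lambda-3\delta_1-\delta_2,
\]
where in $\delta_1$ the marked point lies on the elliptic component. Attaching
$E$ to a variable point of a fixed smooth curve of genus two gives a complete
curve $\Gamma$ in $\mm_{3,1}$. It has degree $-2$ on $\delta_1$ and degree $0$
on $\lambda,\psi,\delta_0,\delta_2$, so it meets both $H$ and $W$. By
assumption it misses $\jmath^{-1}(Z)$. Hence $\jmath^*Z$ is supported on the
boundary.

Now $\jmath^*\lambda=\lambda$, and each $\jmath^*\delta_i$ is a combination of
$\psi$ and boundary classes. Since $\lambda$, $\psi$ and the boundary classes
are independent on $\mm_{3,1}$ \cite{AC}, the coefficient of $\lambda$ in $[Z]$
is zero. This is impossible: a general complete intersection curve in the
Satake compactification lies in $\cM_g$ and has positive intersection with $Z$.
\end{proof}

\subsection{Leading terms and limits of quadrics}\label{sec:leading}
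A \emph{chain} is a sequence of smooth curves, each with distinct \emph{left}
and \emph{right} marked points, in which the right point of each curve is glued
to the left point of the next. Let $f$ be a nonzero section of a line bundle of
degree $d$ on a component $Y$, and let $k$ be the total genus of the components
to the right of $Y$. The \emph{weight} of $f$ is
\[
d-\ord(f)-k-g(Y)\ \text{ at the left point},\qquad
\ord(f)-k\ \text{ at the right point}.
\]
If $f$ has $\varepsilon(f)$ zeros away from the marked points, counted with
multiplicity, then
\begin{equation}\label{eq:change}
(\text{right weight of }f)-(\text{left weight of }f)=g(Y)-\varepsilon(f).
\end{equation}

Let $(L,V)$ be a $\grd$ on $Y$ with a quadric $Q$, and fix one of the marked
points. A basis $f_0,\dots,f_6$ of $V$ is \emph{adapted} to this point if its
members have distinct weights there. Listed in increasing order, these weights
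form the \emph{weight vector} $s=(s_0,\dots,s_6)$, which we also treat as a
set. The weight of a monomial $f_if_j$ is the sum of the weights of its factors.

Write $Q$ in an adapted basis, and consider its terms of lowest vanishing
order. Their common weight $\sigma$ is the \emph{largest} weight of a term of
$Q$ at a left point, and the \emph{smallest} at a right point. For each
unordered pair of integers $\{x,y\}$ with $x+y=\sigma$, allowing $x=y$, let
$c_{xy}$ be the leading Taylor coefficient of the term whose factors have
weights $x$ and $y$. Set $c_{xy}=0$ if there is no such term. The projective
point $c=[c_{xy}]$ does not depend on the adapted basis, the local coordinate
or the trivialization of $L$. We call $(s,\sigma,c)$ the \emph{leading term} of
$Q$. Since $Q$ vanishes on $Y$,
\begin{equation}\label{eq:sum}
\textstyle\sum c_{xy}=0 .
\end{equation}
So at least two coordinates of $c$ are nonzero. Distinct pairs with the same
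sum are nested, in the sense that $x<x'\leq y'<y$, and therefore
\begin{equation}\label{eq:range}
2s_1\leq\sigma\leq2s_5 .
\end{equation}

\begin{definition}
A \emph{limit quadric} on a chain is a $\grd$ with a quadric on each component,
subject to the following condition at every node. If $(s,\sigma,c)$ and
$(s',\sigma',c')$ are the leading terms on the components to the left and to
the right of the node, then $s'=s$ and $\sigma'\leq\sigma$, and $c'=c$ when
$\sigma'=\sigma$.
\end{definition}

\begin{lemma}\label{lem:limit}
Consider a smoothing of a chain over $\CC[[t]]$. A $\grd$ with a quadric on the
geometric generic fiber specializes to a limit quadric on a chain obtained by
inserting rational components at the nodes. Along a section through an end
point of the chain, the vanishing sequence can only increase under this
specialization.
\end{lemma}

\begin{proof}
After a base change and the insertion of rational components, we may assume
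that the total space is regular and that $(L,V)$ and $Q$ are defined over
$\CC((t))$. By \cite[Theorem~2.6]{EH86} we may also assume that the limit
linear series is refined, meaning that the two vanishing sequences at each node
satisfy $a_i+a'_{6-i}=d$. For a component $Y$, let $\cL_Y$ be the extension of
$L$ with degree $d$ on $Y$ and degree $0$ elsewhere, and put
$V_Y=V\cap H^0(\cL_Y)$. The series on $Y$ is $V_Y/tV_Y$. Scaling $Q$ by a power
of $t$ and reducing modulo $t$ gives a quadric $Q_Y$ of this series. The last
assertion of the lemma is semicontinuity.

Let $Y'$ be the component following $Y$. Near the node write $t=zw$, with
$Y=\{w=0\}$. We may take $\cL_{Y'}=\cL_Y(dB)$, where $B$ is the union of $Y$
and the components to its left. There are a basis $f_i$ of $V_Y$ and integers
$0\leq\alpha_i\leq d$ such that the $t^{-\alpha_i}f_i$ form a basis of
$V_{Y'}$. In local trivializations of $\cL_Y$ and $\cL_{Y'}$, these bases are
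$z^{\alpha_i}u_i$ and $w^{d-\alpha_i}u_i$, with $u_i$ regular. The sum of the
vanishing orders of a basis is at most the sum of the vanishing sequence, with
equality only for adapted bases. The two vanishing sequences have total sum
$7d$. Hence the $u_i$ are units, both bases are adapted, and the $i$th section
has the same weight $\alpha_i-k$ on both sides.

Write $Q=\sum\beta_{ij}f_if_j$. The terms of $Q_Y$ are those minimizing
$\ord_t\beta_{ij}$, and the terms of $Q_{Y'}$ are those minimizing
$\ord_t\beta_{ij}+\alpha_i+\alpha_j$. So the weight of a term of $Q_{Y'}$ is at
most the weight of a term of $Q_Y$, and if the weights are equal then both
terms occur in both quadrics. Thus $\sigma'\leq\sigma$. If equality holds, the
same terms lead on both sides, and on both sides their coefficients are
$u_i(0)u_j(0)$ times the leading coefficient of $\beta_{ij}$.
\end{proof}

\section{Constructing the virtual divisors}\label{sec:construction}

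In this section and the next we assume Theorem~\ref{thm:rank}. Its proof, in
\S\ref{sec:chains}, depends only on \S\ref{sec:leading}.

\subsection{An open substack of $\fM$}
Consider triples $(C,L,V)$, where $C\in\fM$, the sheaf $L$ is torsion free of
rank one with $\chi(L)=4$, and $V\subset H^0(L)$ has dimension $7$. They form a
space that is proper over $\fM$, because the compactified Jacobian is
\cite{AK}. Let $\Sigma$ be the locus where some nonzero element of $\Sym^2V$
vanishes on the smooth part of $C$. This can be tested at any $2d+1$ smooth
points, so $\Sigma$ is closed. Let $\fM^\circ\subset\fM$ be the complement of
the image of the closed subset of $\Sigma$ on which $L$ is not invertible. It
is open and contains $\cM_g$.

\begin{lemma}\label{lem:open}
Let $(X,p)$ be as in \S\ref{sec:test}.
\begin{enumerate}
\item No $\mathfrak g^6_{d-1}$ on $X$, and no $\grd$ with a base point, has a
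quadric.
\item The curves $F_0$ and $F_1$ lie in $\fM^\circ$.
\item The image of $\Sigma$ contains none of $F_0$, $F_1$ and $\Delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding the base point $p$ to a $\mathfrak g^6_{d-1}$ gives a $\grd$ with
$a_1(p)\geq2$, so (1) follows from Theorem~\ref{thm:rank}. A noninvertible $L$
on a member of $F_0$ or $F_1$ is the direct image of a line bundle of degree
$d-1$ on $X$, which gives (2). Finally, the curve with a cusp at $p$ belongs to
$F_0$, $F_1$ and $\Delta_0$. A series on it with $L$ invertible pulls back to a
$\grd$ with $a_1(p)\geq2$, so this curve is not in the image of $\Sigma$.
\end{proof}

In particular, the image of $\Sigma$ is a proper closed subset of $\fM$. So a
general curve of genus $g$ has no $\grd$ with a quadric.

\subsection{The degeneracy class}\label{sec:degeneracy}
Take a family of curves in $\fM^\circ$ over a smooth variety $B$ that is not
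contained in the image of $\Sigma$. Working \'etale locally, choose a
Poincar\'e bundle over the relative Picard scheme $P$ of degree $d$, which is
smooth over $B$. Represent its cohomology by a map of vector bundles
$K^0\to K^1$. Let $\cV$ be the tautological subbundle on $\mathrm{Gr}(7,K^0)$.
The zero scheme $G$ of $\cV\to K^1$ parametrizes the series $\grd$. It carries
a localized top Chern class $[G]^\vir$ of dimension $\dim B+g-21$.

The spaces $H^0(L^2)$ form a vector bundle $\cF$ of rank $g+7$. The degeneracy
scheme of the multiplication map $\Sym^2\cV\to\cF$ on $G$ is supported on the
pull back $\Sigma_B$ of $\Sigma$. The Porteous class
\begin{equation}\label{eq:porteous}
c_{g-20}(\cF-\Sym^2\cV)\cap[G]^\vir
\end{equation}
therefore localizes to a class of dimension $\dim B-1$ on $\Sigma_B$. The map
$\Sigma_B\to B$ is proper and not dominant. Pushing the localized class forward
to the image of this map thus gives an actual divisor on $B$.

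These localized classes are independent of the choices, and commute with
\'etale and Gysin pull back \cite[\S\S14.1, 14.4]{Ful}. So they define a
divisor $\fD_g$ on $\fM^\circ$, whose pull back to any $B$ as above is given by
the same construction. By Lemma~\ref{lem:open}, $\Delta_0$ is not a component
of $\fD_g$. Hence $[\fD_g]=a\lambda-b_0\delta_0$, where $a$ and $b_0$ are the
coefficients of the closure of $\fD_g|_{\cM_g}$ in $\mm_g$.

\section{The class of the virtual divisor}

We compute the degrees of $\fD_g$ on $F_0$ and $F_1$, treating both curves and
both genera together. In this section $h=g-1$.

\subsection{Chern classes on the test curves}
Normalize the Poincar\'e bundle on $X\times\Pic^d(X)$ to be trivial along $p$.
Its first Chern class is $d\eta+\gamma$, where $\eta$ is the class of a point
of $X$ and
\[
\eta^2=\eta\gamma=0,\qquad\gamma^2=-2\eta\theta .
\]
The complexes $R\Gamma(X,L)$ and $R\Gamma(X,L^2)$ on $\Pic^d(X)$ have total
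Chern classes $e^{-\theta}$ and $e^{-4\theta}$, and $\theta^h=h!$; see
\cite[Chapters~VII--VIII]{ACGH}.

Regard the factor $X$ as the base of the test curve. Let $\overline P$ be the
bundle of lines $U\subset L|_{N_y}$ over $X\times\Pic^d(X)$, and let $\zeta$ be
the first Chern class of $L|_{N_y}/U$. The sections of $L$ whose restriction to
$N_y$ lies in $U$ form a sheaf $L_U$ on the singular curve, and
\begin{equation}\label{eq:RGamma}
c(-R\Gamma(L_U))=e^\theta(1+\zeta).
\end{equation}
The relative Picard scheme $P$ is the open subset of $\overline P$ where $U$
generates $L|_{N_y}$.

The construction of $G$ extends over $\overline P$. So do $\cF$ and the
multiplication map, if we take $\cF$ to be the fiber product of $H^0(X,L^2)$
and $U^{2}$ over $L^2|_{N_y}$. Over $\overline P\smallsetminus P$ the series
$V$ has a base point on $X$, so the multiplication map is injective there by
Lemma~\ref{lem:open}(1). Consequently $\fD_g\cdot F_i$ is the degree of
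\eqref{eq:porteous} computed over the projective variety $\overline P$.

Filter $L|_{N_y}$ with graded pieces $L|_p$ and $L(-p)|_y$ for $F_0$, and
$L|_y$ and $(L\otimes K_X)|_y$ for $F_1$. Let $\xi_1,\xi_2$ be their first
Chern classes, and put $S_1=\xi_1+\xi_2$ and
$S_2=\xi_1^2+\xi_1\xi_2+\xi_2^2$. Then $L^2|_{N_y}$ has Chern roots $2\xi_1$
and $2\xi_2+\ell\eta$, we have $S_2=-m\eta\theta$, and the coefficient of
$\eta$ in $S_1$ is $n$, with the following values.
\[
\begin{array}{c|cc|ccc}
 &\xi_1&\xi_2&\ell&m&n\\ \hline
F_0&0&(d-1)\eta+\gamma&1&2&d-1\\
F_1&d\eta+\gamma&(d+2h-2)\eta+\gamma&2-2h&6&2d+2h-2
\end{array}
\]
Thus $c(\cF)=e^{-4\theta}\Psi$, where
\[
\Psi=\frac{1+2S_1-2\zeta}{(1+2\xi_1)(1+2\xi_2+\ell\eta)}
=(1+2S_1-2\zeta)(1-2S_1-\ell\eta+4S_2).
\]
Push forward to $X\times\Pic^d(X)$ sends $\zeta,\zeta^2,\zeta^3$ to
$1,S_1,S_2$, and the other powers of $\zeta$ to zero. For
$\pi\colon\overline P\to\Pic^d(X)$ we obtain $\pi_*(\zeta^k\Psi)=0$ when
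$k\geq4$, and
\begin{equation}\label{eq:push}
\begin{aligned}
\pi_*\Psi&=4n+2\ell+8m\theta,&\qquad\pi_*(\zeta\Psi)&=-2n-\ell-4m\theta,\\
\pi_*(\zeta^2\Psi)&=n+2m\theta,&\pi_*(\zeta^3\Psi)&=-m\theta .
\end{aligned}
\end{equation}

\subsection{Top intersection products}
Let $\mathsf s_\nu$ and $\mathsf p_k$ be the Schur polynomials and power sums
in the Chern roots of $\cV^\vee$. The first three power sums for
$\Sym^2\cV^\vee$ are $8\mathsf p_1$, $9\mathsf p_2+\mathsf p_1^2$ and
$11\mathsf p_3+3\mathsf p_1\mathsf p_2$. Newton's identities give
\[
c(-\Sym^2\cV)=\sum\alpha_\nu\mathsf s_\nu
=1+8\mathsf s_1+37\mathsf s_2+28\mathsf s_{11}
+130\mathsf s_3+175\mathsf s_{21}+56\mathsf s_{111}+\cdots .
\]
Put $\mu=(3+\nu_1,\dots,3+\nu_7)$. The Harris--Tu formula \cite{HT} says that
$\mathsf s_\nu\cap[G]^\vir$ pushes forward to
$\det(c_{\mu_i-i+j})_{1\leq i,j\leq7}$ on $\overline P$, where $c=c(K^1-K^0)$
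is the class \eqref{eq:RGamma}.

\begin{lemma}\label{lem:det}
This determinant equals $H(\mu)\sum_kr_k(\mu)\,\zeta^k\theta^{|\mu|-k}$, where
$l_i=\mu_i+7-i$ and
\[
H(\mu)=\frac{\prod_{i<j}(l_i-l_j)}{\prod_il_i!},\qquad
r_k(\mu)=\sum_{i_1<\dots<i_k}(\mu_{i_1}+k-1)(\mu_{i_2}+k-2)\cdots\mu_{i_k}.
\]
\end{lemma}

\noindent
Here $r_0=1$. The $r_k$ are the shifted elementary symmetric functions of
\cite{OO}.

\begin{proof}
By homogeneity we may set $\theta=1$. Write $(z)_j=z(z-1)\cdots(z-j+1)$. For
$0\leq j\leq7$, let $C_j$ be the column with entries $(l_i)_{7-j}/l_i!$. The
$j$th column of our matrix is $C_j+\zeta C_{j-1}$, so the coefficient of
$\zeta^k$ is the minor $M_k$ of $(C_0,\dots,C_7)$ that omits $C_k$.
Vandermonde's formula gives $M_0=H(\mu)$. The polynomial
$\sum(-1)^kM_k\,(z)_{7-k}$ vanishes at each $l_i$, so it equals
$M_0\prod(z-l_i)$. Multiply out this product in the order $i=7,\dots,1$, using
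$(z)_j(z-l)=(z)_{j+1}-(l-j)(z)_j$. This gives $M_k=M_0\,r_k(\mu)$.
\end{proof}

Let $H_0=H(3,\dots,3)$ and $w_\nu=990\,\alpha_\nu H(\mu)/H_0$. We need the
following values.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccccc}
\nu&\emptyset&1&2&11&3&21&111\\ \hline
H(\mu)/H_0&1&\frac7{10}&\frac{14}{55}&\frac7{30}&\frac7{110}&\frac{56}{495}&\frac7{144}\\
w_\nu&990&5544&9324&6468&8190&19600&2695\\
r_1&21&22&23&23&24&24&24\\
r_2&252&270&288&290&306&309&312\\
r_3&2100&2280&2460&2490&2640&2685&2736
\end{array}
\]

\subsection{The slope computation}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Define power series
\[
A_k=e^{-4\theta}\sum_\nu w_\nu r_k(\mu)\,\theta^{|\nu|},\qquad
B_0=A_0,\qquad B_k=A_k-2\theta B_{k-1}.
\]
By Lemma~\ref{lem:det} and \eqref{eq:push}, the push forward of
$c(\cF-\Sym^2\cV)\cap[G]^\vir$ to $\Pic^d(X)$ is
\[
\frac{H_0}{990}\sum_{k=0}^3\theta^{21-k}A_k\,\pi_*(\zeta^k\Psi)
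=\frac{H_0}{990}\,\theta^{19}\,(nB_2-mB_3-\ell\theta B_1).
\]
So, in units of the positive number $h!\,H_0/990$, the degree of $\fD_g$ on the
test curve is the coefficient of $\theta^{g-20}$ in
$nB_2-mB_3-\ell\theta B_1$. The table gives
\begin{align*}
A_0&=990+1584\,\theta+\cdots,\\
A_1&=20790+38808\,\theta+41664\,\theta^2+\cdots,\\
A_2&=249480+498960\,\theta+569352\,\theta^2+473172\,\theta^3+\cdots,\\
A_3&=2079000+4324320\,\theta+5113080\,\theta^2+4398240\,\theta^3+\cdots,
\intertext{and hence}
B_1&=20790+36828\,\theta+38496\,\theta^2+\cdots,\\
B_2&=249480+457380\,\theta+495696\,\theta^2+396180\,\theta^3+\cdots,\\
B_3&=2079000+3825360\,\theta+4198320\,\theta^2+3406848\,\theta^3+\cdots.
\end{align*}
In these units,
\begin{align*}
\fD_{22}\cdot F_0&=24\cdot495696-2\cdot4198320-36828=3463236,\\
\fD_{22}\cdot F_1&=90\cdot495696-6\cdot4198320+40\cdot36828=20895840,\\
\fD_{23}\cdot F_0&=25\cdot396180-2\cdot3406848-38496=3052308,\\
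\fD_{23}\cdot F_1&=94\cdot396180-6\cdot3406848+42\cdot38496=18416664.
\end{align*}
Solving \eqref{eq:test} gives $(a,b_0)=36\,(17121,\,2636)$ for $g=22$, and
$(a,b_0)=\frac{12}{11}(470749,\,72725)$ for $g=23$.
\end{proof}

\section{Quadrics on chains of elliptic curves}\label{sec:chains}

Fix an elliptic curve $E$ over $\Qbar$. A \emph{generic chain of genus $h$}
consists of any number of rational components and $h$ copies of $E$. The $j$th
copy has left point $0$ and right point $q_j\in E(\CC)$, and we require that
$\Qbar(q_1,\dots,q_h)$ have transcendence degree $h$. In particular, no $q_j$
is a torsion point. We compare weight vectors entry by entry.

\begin{proposition}\label{prop:chain}
In each of the following cases, a generic chain of genus $h$ has no limit
quadric whose weight vector is at most $u$ at the left end and at least $v$ at
the right end.
\begin{itemize}
\item[(I)] $h\leq22$, $u=(-3,-2,-1,0,1,2,4)$ and $v=(0,1,2,3,4,5,6)$.
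\item[(II)] $h\leq21$, $u=(-3,-2,-1,0,u_4,u_5,u_6)$ and $v=(0,1,2,3,4,5,7)$,
where $(u_4,u_5,u_6)$ is $(1,2,6)$, $(1,3,5)$ or $(2,3,4)$.
\end{itemize}
\end{proposition}

We first introduce a function that counts pairs of weights. We then study how a
leading term changes across one component, and finally combine the two.

\subsection{Counting pairs}
Let $s=(s_0<\dots<s_6)$ be a vector of integers, and put $|s|=\sum s_i$. Let
$n(s,\sigma)$ be the number of pairs $i\leq j$ with $s_i+s_j\geq\sigma$, and
$m(s,\sigma)$ the number with $s_i+s_j=\sigma$. Define
\[
e(s,\sigma)=n(s,\sigma)+\sigma-|s| ,
\]
so that
\begin{equation}\label{eq:diff}
e(s,\sigma)-e(s,\sigma+1)=m(s,\sigma)-1 .
\end{equation}
A \emph{raise} of $s$ replaces one entry $x$ by $x+1$, where $x+1\notin s$.

\begin{lemma}\label{lem:monotone}
A raise lowers $e(s,\sigma)$ by $0$ or $1$. If $s'\leq s$, then
$e(s',\sigma)\geq e(s,\sigma)$.
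\end{lemma}

\begin{proof}
When $x$ is raised, a pair newly counted by $n$ comes either from $\{x,y\}$
with $y=\sigma-1-x\in s\smallsetminus\{x\}$, or from $\{x,x\}$ with
$2x\in\{\sigma-1,\sigma-2\}$. In the second case $\sigma-1-x$ is $x$ or $x+1$,
so the first case does not occur. Thus $n$ grows by at most one, while $|s|$
grows by one. If $s'\leq s$, we pass from $s'$ to $s$ by repeatedly raising the
last entry in which they differ.
\end{proof}

The next lemma is used only where the weight of the leading term drops. All
weight vectors that we meet will satisfy
\begin{equation}\label{eq:box}
(-3-s_0)_++(-2-s_1)_++(s_5-5)_++(s_6-7)_+\leq2,
\end{equation}
where $x_+=\max(x,0)$.

\begin{lemma}\label{lem:drop}
Suppose $s$ and $s'$ satisfy \eqref{eq:box}, and $s'$ is equal to $s$ or to a
raise of $s$. Then $e(s',j)\geq e(s,\sigma)-1$ whenever
$3\leq j\leq\sigma\leq6$.
\end{lemma}

\begin{proof}
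We first show that \eqref{eq:box} implies $m(s,3)\geq1$ and $m(s,4)\geq1$.
Otherwise, pairing $x$ with $3-x$ or with $4-x$ shows that the intervals
$[-2,5]$, $[-3,6]$ and $[-4,7]$ contain at most $4$, $5$ and $6$ entries of
$s$, respectively. If $s_1\leq-3$, then \eqref{eq:box} puts all seven entries
in $[-4,7]$. So $s_1\geq-2$, and the first interval forces $s_5\geq6$. Then
$s_0\geq-4$ by \eqref{eq:box}, and the third interval forces $s_6\geq8$. Now
\eqref{eq:box} gives $s_5=6$ and $s_0\geq-3$, which puts six entries in the
second interval. This is a contradiction.

Applying this to $s'$ and using \eqref{eq:diff}, we get
$e(s',3)\geq e(s',4)\geq e(s',5)$. In view of Lemma~\ref{lem:monotone}, it
remains to prove that $e(s',5)\geq e(s,6)-1$. This follows from \eqref{eq:diff}
and Lemma~\ref{lem:monotone} if $m(s,5)\geq1$ or $m(s',5)\geq1$. It also holds
if $s'=s$ or if the raised entry is $2$, because then $e(s',5)=e(s,5)$.

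In the remaining case, $s\cup s'$ consists of eight integers, no two of which
sum to $5$. They cannot all lie in $[-4,9]$, so \eqref{eq:box} forces $s_0=-5$.
But then $s_1,\dots,s_6$ lie in $[-2,7]$, and two of them sum to $5$. So this
case does not occur.
\end{proof}

\subsection{Analysis on a single component}
Let $Q$ be a quadric of a $\grd$ on a component $Y$ of a generic chain. Let
$(s,\sigma,c)$ and $(s',\sigma',c')$ be its leading terms at the left and right
points. Any two flags in a vector space are split by a common basis, so we may
write $Q$ in a basis adapted to both points. We denote by $\Qbar(c)$ the field
generated by the ratios of the nonzero coordinates of $c$.

\begin{lemma}\label{lem:rational}
If $Y$ is rational, then $s'\leq s$ and $\sigma'\leq\sigma$. If
$\sigma'=\sigma$, then $c'=c$.
\end{lemma}

\begin{proof}
By \eqref{eq:change}, no weight increases from left to right. If
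$\sigma'=\sigma$, every term of $Q$ has weight $\sigma$ at both points and has
no other zeros. The terms are then proportional as sections, and their factors
keep their weights.
\end{proof}

\begin{lemma}\label{lem:elliptic}
Suppose $Y=(E,0,q)$ is elliptic.
\begin{enumerate}
\item There is a vector $s^-\leq s$ such that $s'$ is $s^-$ or a raise of
$s^-$.
\item We have $\sigma'\leq\sigma$.
\item If $\sigma'=\sigma$, then $c'$ is algebraic over $\Qbar(q,c)$.
\item If $\sigma'=\sigma$ and $e(s',\sigma)<e(s,\sigma)$, then $q$ is algebraic
over $\Qbar(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a basis element $f$ \emph{special} if $\varepsilon(f)=0$. There is at most
one, since $q$ is not torsion. If it exists, its weight goes from some $x_0$ on
the left to $x_0+1$ on the right. By \eqref{eq:change}, the other weights do
not increase.

(1) If there is no special element, then $s'\leq s$. The same holds if
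$x_0\in s'$. Indeed, the element of right weight $x_0$ then has left weight at
least $x_0+1$, and we may exchange the two right weights when comparing $s'$
with $s$. Whenever $s'\leq s$, put $s^-=s'$. Otherwise $x_0\notin s'$, and we
obtain $s^-$ from $s'$ by replacing $x_0+1$ with $x_0$.

(2) At least two terms of $Q$ have left weight $\sigma$, and they have no
common factor. One of them has no special factor, so its right weight is at
most $\sigma$.

\smallskip
From now on assume $\sigma'=\sigma$. Call a term of $Q$ \emph{ordinary} if it
has no special factor. Its left weight is at most $\sigma$ and its right weight
is at least $\sigma$. So both equal $\sigma$, and both factors have
$\varepsilon=1$. By Abel's theorem there is a point $R\in E$, depending only on
the line bundle, such that a section of weight $x$ with $\varepsilon=1$ has its
remaining zero at $R_x=R-xq$. If there is a special element, then
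$R=(x_0+1)q$.

Write $E=\CC/\Lambda$, and let $\vartheta$ be the Weierstrass sigma function,
which is odd and has simple zeros exactly on $\Lambda$. Lift $q$ and $R$ to
$\CC$, and put
\[
\Phi_{xy}(q,R)=
\frac{\vartheta(R-(x+1)q)\,\vartheta(R-(y+1)q)}
{\vartheta(R-xq)\,\vartheta(R-yq)} .
\]
The ratio $\varphi$ of two ordinary terms, with weights $\{x,y\}$ and
$\{x',y'\}$, has divisor $R_x+R_y-R_{x'}-R_{y'}$. Hence
$\varphi(q)/\varphi(0)=\Phi_{xy}/\Phi_{x'y'}$. This ratio is a rational
function of $(q,R)\in E\times E$ defined over $\Qbar$, since up to a scalar
$\varphi$ is the quotient of the equations of two chords of a Weierstrass
cubic. After rescaling $c'$, we have
\begin{equation}\label{eq:transport}
c'_{xy}=\Phi_{xy}(q,R)\,c_{xy}\quad\text{for every ordinary term.}
\end{equation}
If all nonzero coordinates of $c'$ come from ordinary terms, then
\eqref{eq:sum} becomes
\begin{equation}\label{eq:condition}
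\sum_{\text{ordinary}}c_{xy}\,\Phi_{xy}(q,R)=0 .
\end{equation}
This sum then has at least two terms. Below, $\{x,y\}$ denotes its outermost
pair, so $y\geq x+2$.

\smallskip
(3) Suppose there is a special element. Then $R$ is a multiple of $q$. At most
one nonzero coordinate of $c'$ is not given by \eqref{eq:transport}, namely the
one whose pair contains $x_0+1$, and it is determined by \eqref{eq:sum}. So
$c'$ is defined over $\Qbar(q,c)$.

If there is no special element, then \eqref{eq:condition} holds. As a function
of $R$, its left side is not identically zero, because only the outermost term
has a pole at $R=xq$. So $R$ is algebraic over $\Qbar(q,c)$, and by
\eqref{eq:transport} so is $c'$.

(4) By Lemma~\ref{lem:monotone} we cannot have $s'\leq s$. So there is a
special element, $s'$ is the raise of $s^-$ at $x_0$, and
$e(s',\sigma)<e(s^-,\sigma)$. This means that $n(s',\sigma)=n(s^-,\sigma)$.
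Therefore no pair in $s'$ containing $x_0+1$ has sum $\sigma$, and
$\sigma\neq2x_0+1$. In particular \eqref{eq:condition} holds.

Translate all weights so that $x_0=0$. Then $R=q$ and $\sigma\neq1$, and the
factors of ordinary terms have weights different from $0$ and $1$. We have
\[
\Phi_{xy}(q,q)=
\frac{\vartheta(xq)\,\vartheta(yq)}{\vartheta((x-1)q)\,\vartheta((y-1)q)} .
\]
Let $N=\max(|x-1|,|y-1|)$ for the outermost pair. If $\sigma\geq2$, then
$y=N+1$ and $0<|x|<N$. If $\sigma\leq0$, then $N=1-x$ and $0<|x|,|y|<N$. In
both cases $N$ divides neither $x$ nor $y$. So, as a function of $q$, the
outermost term of \eqref{eq:condition} has a pole at the points of exact order
$N$. Every other pair satisfies $0<|x'-1|,|y'-1|<N$ and contributes no pole
there. Thus \eqref{eq:condition} is a nontrivial equation for $q$ over
$\Qbar(c)$.
\end{proof}

\subsection{The counting argument}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
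Suppose there is such a limit quadric. List its leading terms from left to
right, two for each component. Each step in this list crosses a node or a
component. By Lemmas~\ref{lem:rational} and~\ref{lem:elliptic}, $\sigma$ never
increases. Applying \eqref{eq:range} at the two ends gives $2\leq\sigma\leq4$
throughout in case (I), and $2\leq\sigma\leq6$ in case (II).

The weight vectors in the list, together with the intermediate vectors $s^-$,
form a path from $u$ to $v$. Each step of the path is a weak decrease or a
raise, and there are at most $h$ raises. If $s$ lies on the path, the number of
raises of the $i$th entry is at least
\[
(s_i-u_i)_++(v_i-s_i)_+=(v_i-u_i)+(u_i-s_i)_++(s_i-v_i)_+ .
\]
Since $h-|v|+|u|\leq2$ in both cases, summing over $i$ shows that $s$ satisfies
\eqref{eq:box}.

Consider a leading term $(s,\sigma,c)$ with $j$ elliptic components to its
left. Let $\tau$ be the transcendence degree of $\Qbar(q_1,\dots,q_j,c)$ over
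$\Qbar(q_1,\dots,q_j)$. Put $e_0=8$ in case (I) and $e_0=7$ in case (II). We
prove, by induction from left to right, that
\begin{equation}\label{eq:main}
\tau\leq e(s,\sigma)-e_0 .
\end{equation}
By \eqref{eq:sum}, the point $c$ lies in a projective space of dimension
$m(s,\sigma)-2$ defined over $\mathbb Q$. So \eqref{eq:diff} shows that
\begin{equation}\label{eq:restart}
\text{\eqref{eq:main} holds whenever }\ e(s,\sigma+1)\geq e_0-1 .
\end{equation}

\emph{The left end.} In case (I), the values of $n(u,\sigma+1)$ for
$\sigma=2,3,4$ are $7,5,3$, and $|u|=1$. In case (II), the values for
$\sigma=2,3,4,5$ are $9,7,5,4$, the value for $\sigma=6$ is at least $2$, and
$|u|=3$. In both cases $e(s,\sigma+1)\geq e(u,\sigma+1)\geq e_0-1$, so
\eqref{eq:restart} applies.

\emph{A step with $\sigma'=\sigma$.} Across a node or a rational component,
$\tau$ is unchanged and $e$ does not decrease. Across an elliptic component,
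$\tau$ does not increase, by Lemma~\ref{lem:elliptic}(3), and $e$ decreases by
at most one. If $e$ does decrease, then by Lemma~\ref{lem:elliptic}(4) the new
transcendental $q_{j+1}$ is algebraic over $\Qbar(c)$, so $\tau$ decreases too.

\emph{A step with $\sigma'<\sigma$.} Let $s^-$ be as in
Lemma~\ref{lem:elliptic}, with $s^-=s'$ for a node or a rational component.
Since $\tau\geq0$, the inductive hypothesis gives
$e(s^-,\sigma)\geq e(s,\sigma)\geq e_0$. Lemma~\ref{lem:drop} then gives
$e(s',\sigma'+1)\geq e_0-1$, so \eqref{eq:restart} applies.

This proves \eqref{eq:main}. The values of $n(v,\sigma)$ for
$\sigma=2,\dots,6$ are $26,24,22,19,16$. At the right end we therefore have
\[
e(s,\sigma)\leq e(v,\sigma)\leq28-|v|=e_0-1 .
\]
So $\tau<0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The pointed curves that carry a $\grd$ with $a_1(p)\geq2$ and a quadric form a
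closed subset of $\cM_{g-1,1}$. Suppose it is the whole space. Apply
Lemma~\ref{lem:limit} to a smoothing of a generic chain of genus $h=g-1$, with
$p$ specializing to the left end. The vanishing sequence there is at least
$(0,2,3,4,5,6,7)$. Since $d-h=4$, the weight vector is at most
$(-3,-2,-1,0,1,2,4)$. At the right end the weights are vanishing orders, so the
weight vector is at least $(0,1,\dots,6)$. This contradicts case (I) of
Proposition~\ref{prop:chain}.
\end{proof}

\section{Effectivity of the virtual classes}

It remains to prove Theorem~\ref{thm:finite}. We use the following observation,
which is attributed to Schubert in \cite[\S12]{FJP}.

\begin{lemma}\label{lem:ramified}
Let $C$ be a smooth projective curve over an algebraically closed field of
characteristic zero, and let $q\in C$. Every closed subset of positive
dimension in $G^6_d(C)$ contains a series with $a_6(q)\geq7$.
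\end{lemma}

\begin{proof}
Let $\Gamma$ be a smooth complete connected curve mapping to $G^6_d(C)$, and
suppose no member is ramified at $q$. The Wronskian divisor in $C\times\Gamma$
misses $\{q\}\times\Gamma$, so it is pulled back from $C$. Its class on each
fiber is $L^7\otimes K_C^{21}$, so $L$ is constant. The Wronskian is then a
section of $(L^7\otimes K_C^{21})\boxtimes\det\cV^\vee$, so $\det\cV$ has
degree zero. Hence the map from $\Gamma$ to the Grassmannian of $H^0(L)$ is
constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The locus in question is closed, because $\Sigma$ is proper over $\fM$. Suppose
it contains an irreducible divisor, with closure $Z$ in $\mm_g$. Take a generic
chain of genus $g-2$ without rational components, and apply
Lemma~\ref{lem:meet} to its first component and the union of the others. We
find in $Z$ a curve consisting of a smooth tail $(T,p)$ attached to the left
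end of a generic chain of genus $h\leq21$. Either $T$ has genus two, or $T$ is
nonhyperelliptic of genus three and $p$ is not a Weierstrass point.

Smooth this curve inside $Z$, and choose a section $q$ through the right end of
the chain. By Lemma~\ref{lem:ramified}, the geometric generic fiber has a
$\grd$ with a quadric and with $a_6(q)\geq7$. Apply Lemma~\ref{lem:limit} and
discard $T$. We obtain a limit quadric on a generic chain of genus $h$ whose
weight vector at the right end is at least $(0,1,2,3,4,5,7)$.

Its weight vector $s$ at the left end equals that of the series $(L_T,V_T)$ at
$p$. So the line bundle $M_i=L_T(-(s_i+h)p)$ satisfies
\[
\deg M_i=g(T)+3-s_i,\qquad h^0(M_i)\geq7-i .
\]
If $T$ has genus two, Riemann--Roch gives $s\leq(-3,-2,-1,0,1,3,5)$. If $T$ has
genus three, it has no $\mathfrak g^1_2$, and we get
$s\leq(-3,-2,-1,0,2,3,6)$. In this case we also use that $p$ is not a
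Weierstrass point. If $s_4=2$, then $M_4=K_T$, and hence
$(s_4,s_5,s_6)=(2,3,4)$. If $s_6=6$, then $L_T=\cO_T(dp)$, and $h^0(3p)=1$
gives $s_5\leq2$. Thus $(s_4,s_5,s_6)$ is always bounded by $(1,2,6)$,
$(1,3,5)$ or $(2,3,4)$. This contradicts case (II) of
Proposition~\ref{prop:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be a component of $\fD_g$. It meets $\cM_g$, so by
Theorem~\ref{thm:finite} the locus $\Sigma$ is finite over a neighborhood of
the generic point of $Z$. Work on an \'etale chart of this neighborhood, with
the notation of \S\ref{sec:degeneracy}. There $\Sigma$ has the expected
dimension $3g-4$. A degeneracy locus of $\Sym^2\cV\to\cF$ has codimension at
most $g-20$, so $G$ also has the expected dimension along $\Sigma$. Hence $G$
is a local complete intersection there, and $[G]^\vir=[G]$. The localized
Porteous class is then the fundamental cycle of the degeneracy scheme
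\cite[Proposition~14.1 and Theorem~14.4]{Ful}. So $Z$ has positive multiplicity
in $\fD_g$.

Thus $\fD_g$ is effective. By Theorem~\ref{thm:slope} its closure has $b_0>0$
and $a/b_0<13/2$, and \S\ref{sec:slopes} shows that $\mm_g$ is of general type.
\end{proof}

\end{document}
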